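\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bp}{\boldsymbol{\pi}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sm}{\mathsf{m}}
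\newcommand{\sN}{\mathsf{N}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\esm}{e_{\mathrm{sm}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Imag}{Im}

\title[Energy oscillations for the ideal anyon gas]{Energy oscillations and Meissner effect for the ideal anyon gas near fermionic statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the ground state energy of the 2D gas of ideal (point-like) anyons in the thermodynamic limit, for a statistics parameter $\alpha=1-\eps$ close to the fermionic value. We prove that, at order $\eps^2$, it is the sum of an explicit smooth term and an oscillating term. The latter is comparable to the distance from the mean-field filling factor to the integers. Consequently the energy is not monotone in $\alpha$: it has a dip at $\alpha=1-1/q$ for every large integer $q$. At these statistics, an external magnetic field of order $q^{-2}$ raises the energy in proportion to its absolute value. This establishes, to leading order in $1/q$, the Meissner effect predicted by the theory of anyon superconductivity.
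\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Exchanging two anyons multiplies their wave function by $e^{\im\pi\alpha}$. A central question is what this phase does to the energy of many particles. Rougerie and Yang \cite{RY} proved that, in a tight wave-guide, every $\alpha\in(0,2)$ gives the fermionic spectrum to leading order. The reason is that the long-range magnetic interaction encoding the statistics can be gauged away on a line.

In the plane it cannot be gauged away, and each particle sees on average a uniform magnetic field. When $\alpha=1-1/q$ with $q$ an integer, the particles, viewed as fermions, fill exactly $q$ Landau levels of this field. These statistics should thus be energetically favored, and the gas should resist an external field, which would spoil the filling. This is the mechanism of anyon superconductivity, due to Laughlin \cite{Lau}, Fetter, Hanna and Laughlin \cite{FHL,HLF}, and Chen, Wilczek, Witten and Halperin \cite{CWWH}. It rests on mean-field and random phase approximations. For recent work, see the magnetic Thomas--Fermi theory of Levitt, Lundholm and Rougerie \cite{LLR} and the variational study \cite{Zha}.

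Much less is known rigorously, see the review \cite{Lun}. Lundholm and Solovej \cite{LSol} found lower bounds depending on arithmetic properties of $\alpha$, which raised the question of whether the energy itself has such a dependence. Lundholm and Seiringer \cite{LSei} then showed that the energy per particle at unit density lies between two constant multiples of $\alpha\in[0,1]$. Matching asymptotics are known for smeared fluxes when $\alpha$ approaches $0$ \cite{LR,Vis} or $1$ \cite{GR} at a rate tied to the particle number. In the latter case the limiting energy is that of free fermions. For almost bosonic point fluxes, trial states are analyzed in \cite{ALG}.

Here we prove that the Landau levels of the statistical field are visible in the exact many-body energy. The fluxes are point-like, and the thermodynamic limit is taken first, at fixed $\alpha$.

\subsection{The model}

We use the magnetic gauge picture, as in \cite{RY}. Let $\Lambda$ be an open square of area $N$, and
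\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^N\Big(-\im\nabla_j-\frac B2x_j^\perp+\alpha\sum_{k\ne j}K_0(x_j-x_k)\Big)^2,\qquad K_0(x)=\frac{x^\perp}{|x|^2},
\end{equation}
acting on $L^2_{\rm sym}(\Lambda^N)$, where $(s,t)^\perp=(-t,s)$. We take the Friedrichs extension from the core of smooth functions with compact support in $\Lambda^N$ away from the diagonals. The energy per particle is
\[
e(\alpha,B)=\lim_{N\to\infty}N^{-1}\inf\operatorname{spec}H_N,\qquad e(\alpha)=e(\alpha,0).
\]
The limit exists by Lemma \ref{lem:tiling}, and other densities are obtained by scaling. One has $e(2-\alpha)=e(\alpha)$, and $e(1)=2\pi$ is the energy of free fermions.

For $\alpha=1-\eps$ with $\eps>0$, the mean field, its filling factor, and the distance of the latter to the integers are
\[
b=2\pi\eps+B,\qquad \nu=\frac{2\pi}{b},\qquad\theta=\dist(\nu,\Z).
\]
Let $F=\{p\in\R^2:|p|^2<4\pi\}$ be the Fermi disk and $\widehat K_0(k)=-2\pi\im k^\perp/|k|^2$. With $k'=p+p'-k$, define
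\begin{equation}\label{eq:kappa}
\kappa=\int_{\substack{p,p'\in F\\k,k'\notin F}}\frac{\big|\big(\widehat K_0(k-p)-\widehat K_0(k'-p)\big)\cdot(p-p')\big|^2}{|k|^2+|k'|^2-|p|^2-|p'|^2}\,\frac{dp\,dp'\,dk}{(2\pi)^6}\in(0,\infty)
\end{equation}
and
\[
\esm=2\pi-\eps b+\Big(\frac{3\pi}2-\kappa\Big)\eps^2 .
\]

\subsection{Main results and discussion}

\begin{theorem}[\textbf{Energy near fermionic statistics}]\label{thm:main}\mbox{}\\
There is a constant $c>0$ such that, as $\eps\to0^+$ and uniformly for $|B|\le\eps$,
\begin{equation}\label{eq:main}
c\,b^2\theta-o(\eps^2)\le e(1-\eps,B)-\esm\le\frac{b^2}{2\pi}\,\theta(1-\theta)+o(\eps^2).
\end{equation}
\end{theorem}

\begin{theorem}[\textbf{Arithmetic dependence on the statistics}]\label{thm:osc}\mbox{}\\
As the integer $q$ tends to infinity,
\[
e\Big(1-\frac1q\Big)=2\pi-\frac{\pi/2+\kappa}{q^2}+o(q^{-2}),
\]
and, uniformly for $|s|\le1/2$,
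\[
\frac{c|s|-o(1)}{q^2}\le e\Big(1-\frac1{q+s}\Big)-e\Big(1-\frac1q\Big)\le\frac{2\pi|s|+o(1)}{q^2}.
\]
In particular $e$ is not monotone on any interval $(1-\eps,1)$. At $\alpha=1$ it has a strict local maximum and a vanishing derivative, but no Taylor expansion to second order.
\end{theorem}

\begin{theorem}[\textbf{Meissner effect}]\label{thm:meissner}\mbox{}\\
As the integer $q$ tends to infinity, uniformly for $|B|\le\pi q^{-2}$,
\[
c|B|-o(q^{-2})\le e\Big(1-\frac1q,B\Big)-e\Big(1-\frac1q,0\Big)\le|B|+o(q^{-2}).
\]
\end{theorem}

A cost linear in $|B|$ is the energetic form of the Meissner effect \cite{CWWH}. For free fermions the cost is only $O(B^2)$. Our result concerns fields of order $q^{-2}$ as $q\to\infty$. We do not prove a cusp as $B\to0$ at fixed $q$, nor long-range order. Also, the oscillating term in \eqref{eq:main} is determined only up to a constant factor.

Mean-field theory gives the energy $2\pi+b^2\theta(1-\theta)/2\pi$. The exchange terms $-\eps b+3\pi\eps^2/2$ (compare the Hartree--Fock calculation \cite{HLF}) and the correlation term $-\kappa\eps^2$ are as large as the oscillation. To see the oscillation one must therefore compute them exactly. Moreover, the interaction is singular at short distances, and it is not a small perturbation beyond the cyclotron radius $1/\eps$.

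The upper bound (Section \ref{sec:upper}) uses filled Landau levels with pair correlations. The lower bound (Section \ref{sec:lower}) has four steps.
\begin{enumerate}
\item A noisy measurement turns the long-range part of the gauge field into a classical field. Inserting integer vortices makes this field almost constant.
\item We linearize the energy in the remaining gauge field. The square left over controls dense clusters, through the local exclusion principle of \cite{LSol,LSei}.
\item We complete a square in particle-hole variables, in the spirit of \cite{CHN,GHNS}. The errors are bounded by the excitation energy, an idea related to \cite{FLLS}.
\item We estimate the energy of the Fermi sea in the classical field. This combines the index theorem of Aharonov and Casher \cite{AC} with gauge covariant perturbation theory as in \cite{CN}. For constant field and potential, our bound \eqref{eq:traceA} is the one behind the magnetic Li--Yau inequality of \cite{ELV}.
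\end{enumerate}

\section{Preliminaries}

Constants $C,c>0$ do not depend on $\eps,B,N$. The volume is taken large at fixed $\eps$, and $o(1)$ denotes a deterministic quantity tending to zero with $\eps$. We set
\[
\lambda=|\log\eps|,\qquad M=\lambda^{10},\qquad\ell=\eps^{-7/8},
\]
and write $X\prec Y$ for $X\le C\lambda^CY$. We fix a smooth radial probability density $\varphi$ supported in the unit disk, and put $\varphi_t=t^{-2}\varphi(\cdot/t)$.

\subsection{Fermionic gauge and localization}

Identify $x_j$ with $z_j\in\mathbb C$, multiply the wave function by $\prod_{j<k}(z_j-z_k)/|z_j-z_k|$, and conjugate. The form of \eqref{eq:H} becomes $\sum_j\|D_j\Psi\|^2$ on antisymmetric functions, with
\[
D_j=-\im\nabla_j+\frac B2x_j^\perp+\eps\sum_{k\ne j}K_0(x_j-x_k).
\]
By Hardy's inequality for odd functions, all antisymmetric functions in $H^1_0(\Lambda^N)$ belong to the form domain. The interaction between particles in disjoint squares is a pure gauge.

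\begin{lemma}[\textbf{Tiling}]\label{lem:tiling}\mbox{}\\
Consider a mixture of states with various particle numbers in a square of area $A$, with Dirichlet conditions. Suppose its mean energy is $E$ and its mean particle number is within $\tau A$ of $A$, where $0<\tau\le1/4$. Then $\limsup_N N^{-1}\inf\operatorname{spec}H_N\le E/A+C\tau$.
\end{lemma}

\begin{proof}
Place about $(1-2\tau)N/A$ copies of the square in $\Lambda$, and fill them with magnetic translates of the states of the mixture, in the proportions given by their weights. Put the $O(\tau N)$ missing particles in separate squares of side $c$ in the unused area. After a gauge transformation the energies add up. Applying this to ground states, with $\tau\to0$, also shows that the limit defining $e$ exists.
\end{proof}

We use one published result on anyons, the local exclusion principle of \cite{LSei}: for $B=0$ and $0\le\alpha\le1$, the Neumann energy of $n$ anyons in a square $Q$ is at least $c\alpha(n-1)/|Q|$. Dividing $Q$ into at most $n/2$ equal squares improves this to $c\alpha n(n-1)/|Q|$. A small field $B$ is harmless if $Q$ has side at most $4$. So, with $n_Q$ the number of particles in such a square, for any $f\ge0$,
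\begin{equation}\label{eq:excl}
\sum_j\int\one_Q(x_j)f(n_Q)|D_j\Psi|^2\ge\frac c{|Q|}\int f(n_Q)\,n_Q(n_Q-1)|\Psi|^2 .
\end{equation}

\subsection{Particles and holes}\label{sec:ph}

Let $\bp=-\im\nabla+\cA$ and $H=\bp^2-\mu-V$ be one-body operators, $P=\one(H<0)$, and $\Omega$ the Fermi sea. One-body operators $T$ act on the fermionic annihilation field $\psi(x)$ through the variable $x$, and $\|(T\psi)(x)\|\le\|T\|_{2\to\infty}$. The fields
\[
u=(1-P)\psi,\qquad v=(P\psi)^*,\qquad\tilde v=(\bp P\psi)^*
\]
annihilate $\Omega$, and $\psi=u+v^*$. A subscript $\zeta$ means that $\psi$ is replaced by $\zeta(H)\psi$. For $K$ a radial multiple of $K_0$, put
\begin{align*}
W[K,\zeta]&=2\iint K(x-y)\cdot\tilde v_\zeta(x)v_\zeta(y)u_\zeta(y)u_\zeta(x)\,dx\,dy,\\
S[K,\zeta]&=\int_0^\infty W[K,\zeta e^{-t|\cdot|}]\,dt .
\end{align*}
The coefficients of $S$ in an eigenbasis of $H$ are those of $W$ divided by the sum of the four excitation energies. Finally, fix $\chi_0\in C_c^\infty(\R;[0,1])$ equal to $1$ near $0$, and for large $R$ put
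\begin{gather*}
K_R=K_0*(\varphi_{1/R}-\varphi_R),\qquad\psi_R=\chi_0(H/R)\psi,\\
Z_R(x)=\int K_R(x-y)\psi_R^*(y)\psi_R(y)\psi_R(x)\,dy .
\end{gather*}
By Newton's theorem $K_R$ is smooth with compact support.

\begin{lemma}[\textbf{The free Fermi sea}]\label{lem:free}\mbox{}\\
Let $H=-\Delta-4\pi$ on $\R^2$.
\begin{enumerate}
\item[(i)] Let $\widehat K,\widehat{K'}$ be bounded by $C/|k|$ and tend to $\widehat K_0$, and let $0\le\zeta,\zeta'\le1$ tend to $1$, almost everywhere. Then $\langle S[K,\zeta]^*\Omega,W[K',\zeta']^*\Omega\rangle$, taken per unit area, tends to $\kappa\in(0,\infty)$.
\item[(ii)] As $R\to\infty$, $Z_R(0)\Omega$ converges to a vector $\Xi$ with $\|\Xi\|^2=3\pi/2$. The limit is the same if $K_R$ and $\psi_R$ are replaced by $K_0-\varphi_R*K_0$ and $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Wick's theorem the quantity is \eqref{eq:kappa} with the modified kernels and with cut-offs. The integrand is at most $C(|k-p|^{-2}+|k'-p|^{-2})$ divided by the energy denominator. Fix $l=k-p$, and put $\xi_p=4\pi-|p|^2$. The denominator is at least $2(\xi_p\xi_{p'})^{1/2}$, and at least $c|l|^2$ for large $l$. Also $\xi_p,\xi_{p'}\le C|l|$. So the integral of its inverse over $p,p'$ is at most $C\min(|l|,|l|^{-2})$, and dominated convergence applies. The integrand of \eqref{eq:kappa} is not identically zero, so $\kappa>0$.

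(ii) Use the measure $dp/(2\pi)^2$. The vector has a one-hole component with amplitude $\int_F\widehat K_R(p-p')\,dp'$. It also has a component with one particle and two holes, with amplitude $\widehat K_R(k-p)-\widehat K_R(k-p')$ times a cut-off. Both converge in $L^2$, since $|\widehat K_R|\le C|k|^{-1}$ and $|\nabla\widehat K_R|\le C|k|^{-2}$. By Newton's theorem, $|\int_F\widehat K_0(k-p)\,dp|$ equals $|k|/2$ in $F$ and $2\pi/|k|$ outside. With $s=|k|^2/4\pi$, this gives
\[
\|\Xi\|^2=\int_0^1\pi s\,ds+\pi\int_1^\infty\Big(\log\frac s{s-1}-\frac1s\Big)ds=\frac\pi2+\pi .
\]
The same argument applies to the second family of vectors.
\end{proof}

\subsection{Almost constant magnetic fields}\label{sec:onebody}

Let $\T$ be a large square torus, and $\bp$ the momentum of a connection on a line bundle over $\T$, with field $\bar b+\beta$, where $\int\beta=0$. Put $h=\bp^2$ and $H=h-\mu-V$. We assume $\eps\le\bar b\le10\eps$, $|\mu-4\pi|\le C\eps$ and
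\begin{equation}\label{eq:adm}
|\beta|+\ell|\nabla\beta|\le CM\eps^2,\qquad|V|+\ell|\nabla V|\le CM\eps .
\end{equation}
Near a point $y$, taken as the origin, we use the transversal gauge and a comparison operator on $\R^2$:
\begin{gather*}
\cA(x)=\Big(\frac{\bar b}2+\tilde\beta(x)\Big)x^\perp,\qquad\tilde\beta(x)=\int_0^1t\beta(tx)\,dt,\\
H^y=\Big(-\im\nabla+\frac{\bar b}2x^\perp\Big)^2-\mu-V(y).
\end{gather*}
The function $P^y=\one(H^y<0)\delta_y$ is radial about $y$. An \emph{$\eta$-step} is a smooth function $s$ that decreases from $1$ to $0$ within distance $C\eta$ of some $E\in[-C,C]$, with $|s^{(j)}|\le C_j\eta^{-j}$.

\begin{lemma}[\textbf{Local spectral estimates}]\label{lem:local}\mbox{}
\begin{enumerate}
\item[(i)] For intervals $I\subset[-C,C]$ with $|I|\ge M\eps$, the $L^2\to L^\infty$ norms of $\one_I(H)$ and $\bp\one_I(H)$ are at most $C|I|^{1/2}$. For $\xi\ge1$, those of $\one(H\le\xi)$ and $\bp\one(H\le\xi)$ are at most $C\xi^{1/2}$ and $C\xi$.
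\item[(ii)] The function $r=P(\cdot,y)-P^y$ satisfies $|r|+|\bp r|\le CM\lambda\eps$ within distance $3\ell$ of $y$.
\item[(iii)] For an $\eta$-step $s$ with $\eps\le\eta\le1$,
\[
|s(H)(y,y)-s(H^y)(y,y)|\le CM\eps/(\ell\eta).
\]
If $V=t\beta$ with $|t|\le1$, the $L^2(dy)$ norm of the left side is at most $C\eps^{-1}\|\beta\|_2+o(\eps)|\T|^{1/2}$.
\item[(iv)] Let $\phi$ be supported in $[-\lambda^2,\lambda^2]$, with $|\phi^{(j)}|\prec1$ for each $j$. The kernels of $\phi(H)$, $\bp\phi(H)$ and $\bp\phi(H)\bp$ are $\prec(1+|x-x'|)^{-j}$ for each $j$. Within distance $\eps^{-1/20}$ of $y$, they differ from those for $-\Delta-4\pi$ by $O(\eps^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For smooth functions of $H$ we may lift to the plane, since this changes the kernels by an amount vanishing as $\T$ grows. Derivatives are handled by the interior estimate
\begin{equation}\label{eq:interior}
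|\bp f(x)|\le C\sup_{|x'-x|\le t}\big(t^{-1}|f(x')|+t|Hf(x')|\big),\qquad0<t\le1 .
\end{equation}
The second half of (i) follows from \eqref{eq:interior} and the diamagnetic inequality for $e^{-H/\xi}$. Part (iv) is the usual consequence of the Helffer--Sj\"ostrand formula, the Combes--Thomas estimate and the resolvent identity. Indeed, within distance $\eps^{-1/10}$ of $y$, the coefficients of $H$ and $-\Delta-4\pi$ differ by $O(\eps^{9/10})$.

For the rest, note that $x^\perp\cdot\nabla$ kills radial functions. On these, $H-H^y$ is therefore multiplication by
\[
\se=|x|^2(\bar b\tilde\beta+\tilde\beta^2)-\im x^\perp\cdot\nabla\tilde\beta-V(x)+V(0),
\]
and $|\se|\le CM\eps\big(\eps^2|x|^2+\eps|x|/\ell+\min(1,|x|/\ell)\big)$. Let $\eps\le\xi\le1$, $|E|\le C$ and $|z-E|\le C\xi$. The radial function $G_z=(H^y-z)^{-1}\delta_y$ satisfies
\[
\big\||x|^jG_z\big\|_2\le C\xi^{1/2}|\Imag z|^{-1-j},\qquad j=0,1,2.
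\]
For $j=0$ this is a sum over Landau levels, and the Combes--Thomas argument gives the other cases. Hence
\[
w_\xi(y):=\xi^{-3/2}\int_{|z-E|\le C\xi}\Big(\frac{|\Imag z|}\xi\Big)^3\|\se G_z\|_2\,d^2z\le CM\eps\min\Big(1,\frac1{\ell\xi}\Big).
\]
Call $\phi$ a $\xi$-bump if it is supported within $C\xi$ of $E$ and $|\phi^{(j)}|\le C_j\xi^{-j}$. Put $r_\phi=\phi(H)\delta_y-\phi(H^y)\delta_y$. Since $(H-z)^{-1}\delta_y-G_z=-(H-z)^{-1}\se G_z$, the Helffer--Sj\"ostrand formula gives
\begin{equation}\label{eq:bump}
\|r_\phi\|_2\le C\xi^{-1/2}w_\xi,\qquad\|\se\,\phi(H^y)\delta_y\|_2\le C\xi^{1/2}w_\xi .
\end{equation}
As $\|\phi(H^y)\delta_y\|_2\le C\xi^{1/2}$, this and \eqref{eq:interior} prove (i).

For (ii), take $E=0$ and $\xi\ge M\eps$. We have $Hr_\phi=r_{t\phi}-\se\,\phi(H^y)\delta_y$, where $t\phi(t)/\xi$ is again a bump. Thus $\|(H-\im\xi)r_\phi\|_2\le C\xi^{1/2}M\eps$. By (i), $\|(H-\im\xi)^{-1}\|_{2\to\infty}\le C\xi^{-1/2}$, so $|r_\phi|\le CM\eps$. The same identity now gives $|Hr_\phi|\le CM\eps$ for $|x|\le4\ell$, and \eqref{eq:interior} bounds $\bp r_\phi$. On the spectrum, $\one_{(-\infty,0)}$ is a sum of $O(\lambda)$ such bumps and a bounded function supported in $[-CM\eps,0]$. The latter is covered by (i).

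For (iii), let $w=\sum_\xi w_\xi$, summed over dyadic $\xi\in[\eta,1]$. A bump is a product of two bumps, so \eqref{eq:bump} bounds the error in its diagonal kernel by $C(w_\xi+w_\xi^2/\xi)$. If $w(y)\le\eta$, decomposing $s$ into bumps gives a total error $Cw(y)$. If $w(y)>\eta$, enclose $s$ between two $w(y)$-steps and apply the same argument to them. Their values for $H^y$ differ by at most $Cw(y)$. So the error is always at most $Cw(y)$, which gives the pointwise bound. If $V=t\beta$, the dependence of $G_z$ on $V(y)$ is absorbed by enlarging the domain of $z$. Minkowski's inequality then yields
\[
\|w_\xi\|_2\le C\eps\xi^{-2}\|\beta\|_2+CM\eps^2(\ell\xi)^{-1}|\T|^{1/2},
\]
and we sum over $\xi\ge\eps$.
\end{proof}

By (i) and (iv), the kernel of $P$ converges near $y$, locally uniformly and uniformly in $y$, to that of the free Fermi sea. We write $H_-=-HP$.

\begin{prop}[\textbf{Energy of the Fermi sea}]\label{prop:trace}\mbox{}\\
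Under the above assumptions,
\begin{equation}\label{eq:traceA}
\Tr H_-\le\frac1{8\pi}\int_\T(\mu+V)^2+o(\eps^2)|\T| .
\end{equation}
If $V=0$ and $\dist(\mu,(2\Z+1)\bar b)\ge\bar b/4$, then
\begin{equation}\label{eq:traceB}
\Tr H_-\le\frac{\bar b|\T|}{2\pi}\sum_{n\ge0}\big(\mu-(2n+1)\bar b\big)_++C\eps^{-2}\|\beta\|_2^2+o(\eps^2)|\T| .
\end{equation}
\end{prop}

\begin{proof}
Let $\Pi=\bp_1-\im\bp_2$. Then $\Pi^*\Pi=h-\bar b-\beta$ and $\Pi\Pi^*=h+\bar b+\beta>0$ have the same non-zero eigenvalues, and $\dim\ker\Pi=n_0:=\bar b|\T|/2\pi$ by the index theorem.

Let $f$ be a smooth function vanishing at large arguments, such that $-f'$ is an $\eta$-step. Put $\tilde f(t)=\sum_{n\ge0}f(t+(2n+1)\bar b)$, so that $f(t)=\tilde f(t-\bar b)-\tilde f(t+\bar b)$. From $\Tr\tilde f(\Pi^*\Pi)-\Tr\tilde f(\Pi\Pi^*)=n_0\tilde f(0)$ we obtain
\begin{equation}\label{eq:susy}
\Tr f(h)-n_0\sum_{n\ge0}f\big((2n+1)\bar b\big)=\sum_\pm\int_0^1\!\!\int_\T\beta(y)\,\tilde f'(h\pm\bar b\pm t\beta)(y,y)\,dy\,dt .
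\end{equation}
On the spectrum, $-\tilde f'$ is a sum of $O(1/\eps)$ steps, and we apply Lemma \ref{lem:local}(iii) to each. The comparison values are constant up to $O(|\beta(y)|)$, and constants drop out because $\int\beta=0$. Thus the absolute value of \eqref{eq:susy} is at most
\begin{equation}\label{eq:susyerr}
\min\Big\{\frac{CM^2\eps^2}{\ell\eta}|\T|,\ C\eps^{-2}\|\beta\|_2^2+o(\eps^2)|\T|\Big\}.
\end{equation}
For \eqref{eq:traceB}, take $f$ to be $(\mu-t)_+$ convolved with an even mollifier supported in $[-\bar b/8,\bar b/8]$. It dominates $(\mu-t)_+$, with equality at the Landau levels.

For \eqref{eq:traceA}, put
\[
f_E(t)=\frac1{2\bar b}\int_{-\bar b}^{\bar b}(E+t'-t)_+\,dt',\qquad G(E)=\Tr f_E(h-V)-\frac1{8\pi}\int_\T(E+V)^2 .
\]
By convexity $f_\mu(t)\ge(\mu-t)_+$, so it suffices to show $G(\mu)=o(\eps^2)|\T|$. Let $\eta=\eps^{3/4}$, and let $\overline G$ be the average of $G$ over $|E-\mu|\le\eta$ against a smooth even weight. For $E>0$ we have the exact identity
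\[
\frac{\bar b}{2\pi}\sum_{n\ge0}f_E\big((2n+1)\bar b\big)=\frac{E^2}{8\pi}.
\]
When $V=0$, this and \eqref{eq:susyerr} give $\overline G=o(\eps^2)|\T|$, because $\ell\eta=\eps^{-1/8}$. Now replace $V$ by $tV$ and differentiate in $t$. By Lemma \ref{lem:local}(iii) and the derivative of the same identity, $|\partial_t\overline G|\le C\|V\|_1M\eps/(\ell\eta)$. So $\overline G=o(\eps^2)|\T|$ in general.

It remains to remove the average. Let $\sN(E)$ count the eigenvalues of $h-V$ below $E$. Let $|E-\mu|\le1$ and $U=E+V$. Comparing $T^*T$ and $TT^*$ for $T=\Pi U^{-1/2}$, we see that $\Pi^*\Pi-U$ has exactly $n_0$ more negative eigenvalues than the form
\[
\phi\mapsto\|U^{-1/2}\Pi^*U^{1/2}\phi\|^2-\langle\phi,U\phi\rangle .
\]
With $\varsigma=M\eps/\ell$, this form lies between $(1\pm\varsigma)\Pi\Pi^*-U\pm C\varsigma$. Therefore
\[
\sN(E+\bar b-C\varsigma)\le\sN(E-\bar b)+n_0\le\sN(E+\bar b+C\varsigma).
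\]
In particular, at most $C\eta|\T|$ eigenvalues lie within $2\eta$ of $\mu$. Since $2\bar b\,G''(E)=\sN(E+\bar b)-\sN(E-\bar b)-n_0$, we conclude that
\[
|G(\mu)-\overline G|\le\eta\int_{|E-\mu|\le\eta}|G''|\le\frac{C\eta^2\varsigma}{\eps}|\T|=CM\eps^{19/8}|\T| .\qedhere
\]
\end{proof}

\section{Energy upper bound}\label{sec:upper}

In this section we prove the second inequality in \eqref{eq:main}. Let $\bp=-\im\nabla+bx^\perp/2$ and $H=\bp^2-4\pi$ on $\R^2$. Let $\gamma_0$ equal $1$ on the lowest $\lfloor\nu\rfloor$ Landau levels, $\nu-\lfloor\nu\rfloor$ on the next one, and $0$ above. Let $\omega_0$ be the gauge-invariant quasi-free state with one-body density matrix $\gamma_0$. It has density $1$ and kinetic energy $2\pi+b^2\theta(1-\theta)/2\pi$ per unit area. Moreover $\gamma_0=P$ where $|H|>b$.

Fix a large $R$ and $\zeta\in C_c^\infty(\R\setminus\{0\};[0,1])$ equal to $1$ for $1/R\le|t|\le R$. Constants may depend on $R$. Let $\Lambda'$ be a square of side $L=\eps^{-3}$, and let $S$ be $S[K_R,\zeta]$ with the $x$-integral restricted to $\Lambda'$. This operator is bounded, conserves the particle number, and its four fields annihilate $\omega_0$. Put
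\[
\omega_t=\omega_0\big(e^{-t(S-S^*)}\cdot e^{t(S-S^*)}\big),\qquad0\le t\le\eps .
\]
Let $\chi\in C_c^\infty(\Lambda';[0,1])$ equal $1$ at distance more than $1$ from the boundary, with $|\nabla\chi|\le C$. Our trial state is the $\chi$-localization of $\omega_\eps$ in Fock space \cite{Lew}, whose reduced density matrices are those of $\omega_\eps$ multiplied by $\chi$ in each variable. Define
\begin{gather*}
f_x=\chi^2K_0(x-\cdot),\qquad a(x)=\int f_x(y)\big(\psi^*(y)\psi(y)-1\big)dy,\\
\mathcal H_0=\int\chi^2(\bp\psi)^*\cdot\bp\psi,\qquad\mathcal H_1=2\re\int\chi^2(\bp\psi)^*\cdot a\psi,\qquad\mathcal H_2=\int\chi^2\psi^*a^2\psi .
\end{gather*}

\begin{lemma}[\textbf{Energy of the correlated state}]\label{lem:trial}\mbox{}\\
We have $\omega_\eps(\psi^*a^2\psi(x))\prec1$ for $x\in\Lambda'$, and
\[
L^{-2}\omega_\eps(\mathcal H_0+\eps\mathcal H_1+\eps^2\mathcal H_2)=2\pi+\frac{b^2}{2\pi}\theta(1-\theta)-\eps b+\Big(\frac{3\pi}2-\kappa_R\Big)\eps^2+o(\eps^2),
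\]
where $\kappa_R\to\kappa$ as $R\to\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: Taylor remainders.} The states $\omega_t$ contain no particles above a fixed energy. In products with all $\psi^*$ on the left we may thus replace $\psi$ by $\psi_{R_0}$, for a large fixed $R_0$. All fields are then smeared with functions that decay rapidly around some point, uniformly in $\eps$. Call an even product of boundedly many such fields a monomial. By the anticommutation relations, the commutator of a monomial with $S-S^*$ is an integral of monomials with total weight $O(1)$.

Let $a_0(x)$ be $a(x)$ with $\psi$ replaced by $\psi_{R_0}$. The integrand of $S$ at a point $z$ conserves the particle number, so in its commutator with $a_0(x)$ we may subtract any constant from $f_x$. Hence $[a_0(x),S-S^*]$ is an integral of monomials with total weight at most
\[
C+C\int_{|y-x|>1}|\nabla f_x|\,dy\le C\lambda .
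\]
Under $\omega_0$, $a_0(x)$ has mean zero and variance $O(\lambda)$. It follows that $\omega_t(a_0(x)^2)\prec1$.

The operator $\psi^*a^2\psi(x)$ may be replaced by $\psi_{R_0}^*a_0^2\psi_{R_0}(x)$ plus monomials of total weight $O(\lambda)$. Here the singularity of $|f_x(y)|^2$ is cancelled by the vanishing of $\psi_{R_0}(y)\psi_{R_0}(x)$ at $y=x$. This proves the first claim. It also shows that $|\partial_t^{3-j}\omega_t(\mathcal H_j)|\prec L^2$ for $j=0,1,2$. So we may expand to total order $\eps^2$, with an error $\prec\eps^3L^2$.

\emph{Step 2: values at $t=0$.} The direct term of $\omega_0(\mathcal H_1)$ vanishes. In the symmetric gauge centered at $y$, the function $\gamma_0(\cdot,y)$ is radial. Thus $K_0(x-y)\cdot\bp_x\gamma_0(x,y)=\frac b2\gamma_0(x,y)$, and
\[
\omega_0(\mathcal H_1)=-b\iint\chi^2(x)\chi^2(y)|\gamma_0(x,y)|^2=-b(1+o(1))L^2 .
\]
We used $\int|\gamma_0(x,y)|^2dx\le1$ and the local convergence of $\gamma_0$ to the free Fermi sea.

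For $\mathcal H_2$, split $K_0=(K_0-\varphi_{R'}*K_0)+\varphi_{R'}*K_0$. By local convergence and Lemma \ref{lem:free}(ii), the first part contributes $3\pi/2$ per unit area when $\eps\to0$ and then $R'\to\infty$. For the second part, let $f$ be real and $\eps\le\eta\le1$. We treat the energies within $C\eta$ of $4\pi$ separately, and use the commutator $[\bp^2,f]$ for the others. This bounds the standard deviation of $\int f\psi^*\psi$ by
\[
\|(1-\gamma_0)^{1/2}f\gamma_0^{1/2}\|_{\rm HS}\le C\eta^{1/2}\|f\|_2+C\eta^{-1}\|\nabla f\|_2 .
\]
The function $\chi^2(\varphi_{R'}*K_0)(x-\cdot)$ is a sum of $O(\lambda)$ pieces at dyadic distances $r\ge R'$, with $\|f\|_2\le C$ and $\|\nabla f\|_2\le Cr^{-1/2}$. Taking $\eta=\max(\eps,r^{-1/3})$ gives a total of $C(\lambda\eps^{1/2}+R'^{-1/6})$. The commutator of this part of $a(x)$ with $\psi_{R_0}(x)$ is $O(1/R')$. Hence $\omega_0(\mathcal H_2)=(3\pi/2+o(1))L^2$.

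\emph{Step 3: derivatives at $t=0$.} By Wick's theorem the first derivative of $\omega_t(\mathcal H_0)$ vanishes. The first derivative of $\omega_t(\mathcal H_1)$ is $-2\re\omega_0(S\mathcal H_1)$, in which every field of $S$ is contracted with a field of $\mathcal H_1$. This term and the second derivative of $\omega_t(\mathcal H_0)$ involve only rapidly decaying kernels. Per unit area they converge to their values in the free Fermi sea. There they contribute $-\kappa_R\eps^2$, where
\[
-\kappa_R=\big\langle S[K_R,\zeta]^*\Omega,W[K_R,\zeta]^*\Omega\big\rangle-2\re\big\langle S[K_R,\zeta]^*\Omega,W[K_0,1]^*\Omega\big\rangle
\]
per unit area. Lemma \ref{lem:free}(i) gives $\kappa_R\to\kappa$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
On $\Lambda'$, the vector potential $Bx^\perp/2+\eps K_0*\chi^2$ is gauge equivalent to $bx^\perp/2$ plus a bounded field supported in the boundary layer. We use the trial state in this gauge. Its energy differs from $\omega_\eps(\mathcal H_0+\eps\mathcal H_1+\eps^2\mathcal H_2)$ only by terms with a particle in the boundary layer. These are $\prec L$, by the first claim of Lemma \ref{lem:trial} and the bound $C\min(1,|x-y|^2)$ on the pair density. The mean particle number is $L^2+O(L)$, since $S$ conserves it locally. Apply Lemma \ref{lem:tiling} with $\tau=C/L=C\eps^3$, then let $\eps\to0$ and $R\to\infty$.
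\end{proof}

\section{Energy lower bound}\label{sec:lower}

Let $\Psi_0$ be a normalized antisymmetric function in the core, with energy $E_0=\sum_j\|D_j\Psi_0\|^2\le CN$. By the upper bound it suffices to consider such functions.

\subsection{Reduction to an almost constant field}

Let $\Lambda_t$ be the $t$-neighborhood of $\Lambda$, and
\[
\Gamma=\varphi_\ell*\varphi_\ell,\qquad K^\ell=K_0-\varphi_\ell*\Gamma*K_0 .
\]
By Newton's theorem, $K^\ell$ is $K_0$ times a decreasing radial function with values in $[0,1]$, supported in $|x|\le3\ell$.

\begin{lemma}[\textbf{A classical long-range field}]\label{lem:measure}\mbox{}\\
There are a random normalized core function $\Psi$, with one-body density $\rho$, a random function $\varrho$ supported in $\Lambda_{2\ell}$, and a random vector potential $\cA_0$ with $\curl\cA_0=b+2\pi\eps\,\Gamma*\varrho$ on $\Lambda$, with the following properties. Put
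\begin{gather*}
\widetilde D_j=-\im\nabla_j+\cA_0(x_j)+\eps\sum_{k\ne j}K^\ell(x_j-x_k),\\
\cE=\sum_j\|\widetilde D_j\Psi\|^2,\qquad\cN=\sum_j\|(\widetilde D_j-D_j)\Psi\|^2 .
\end{gather*}
Then $\E\cE\le E_0+C\eps^{11/4}N$, $\E\cN\le C\eps^{11/4}N$, and
\begin{equation}\label{eq:noise}
\E\|\varrho-(\Gamma*\rho-1)\|^2_{L^2(\Lambda_{2\ell})}\le C\eps^{5/2}N .
\end{equation}
\end{lemma}

\begin{proof}
For $X=(x_1,\dots,x_N)$, let $Y_X=\sum_j(\varphi_\ell*K_0)(\cdot-x_j)\in L^2(\Lambda_{3\ell};\R^2)$. Let $\mathbb P$ be the law of white noise $Y$ on $\Lambda_{3\ell}$ with covariance $\eps^{-1}$. The density of its shift by $Y_X$ is
\[
p(X,Y)=\exp\big(\eps\langle Y_X,Y\rangle-\tfrac\eps2\|Y_X\|^2\big),
\]
which is smooth and symmetric in $X$. Give $Y$ the law $\|\sqrt p\,\Psi_0\|^2d\mathbb P$, and set
\[
\Psi=\frac{\sqrt p\,\Psi_0}{\|\sqrt p\,\Psi_0\|},\qquad\cA_0=\frac B2x^\perp+\eps\,\Gamma*Y,\qquad\varrho=\Big(\frac{\curl(\varphi_\ell*Y)}{2\pi}-1\Big)\one_{\Lambda_{2\ell}} .
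\]
In the joint law, $X$ has density $|\Psi_0|^2$ and $Y'=Y-Y_X$ is an independent white noise. We have $\widetilde D_j-D_j=\eps(\Gamma*Y')(x_j)$ and
\[
\widetilde D_j(\sqrt p\,\Psi_0)=\sqrt p\,\Big(D_j+\eps(\Gamma*Y')(x_j)-\frac{\im\eps}2\langle\nabla_jY_X,Y'\rangle\Big)\Psi_0 .
\]
Given $X$, the two added terms are centered, with variance at most $C\eps\ell^{-2}=C\eps^{11/4}$. This proves the first two bounds. Finally, $\varrho+1-\sum_j\Gamma(\cdot-x_j)=\curl(\varphi_\ell*Y')/2\pi$ has variance $C\eps^{-1}\ell^{-4}=C\eps^{5/2}$. Conditioning on $Y$ gives \eqref{eq:noise}.
\end{proof}

We now fix a realization. Let $\rho_2$ be the pair density of $\Psi$, and let $\langle\cdot\rangle$ denote expectation in $\Psi$. Put
\[
\cB=N+\cE+\cN+\|\varrho\|_2^2 .
\]
From now on $Q$ runs over a grid of unit squares. Applying \eqref{eq:excl} on shifted grids gives, for $t\le1$,
\begin{equation}\label{eq:crude}
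\begin{gathered}
\iint_{|x-y|\le t}\rho_2\le Ct^2(\cE+\cN),\\
\|\Gamma*\rho\|_2^2\le C\sum_Q\langle n_Q^2\rangle\le C(N+\cE+\cN).
\end{gathered}
\end{equation}
In particular $\E\cB\le CN$. Let $\tilde\varrho$ be $\varrho$ truncated to the range $[-M\eps,M\eps]$, and
\[
\cG=\int\varrho\tilde\varrho=\|\tilde\varrho\|_2^2+M\eps\|\varrho-\tilde\varrho\|_1 .
\]
Embed $\Lambda$ in a torus $\T$ of side $\lceil\sqrt N+\eps^{-2}\rceil$.

\begin{lemma}[\textbf{Removing large fields by vortices}]\label{lem:vortex}\mbox{}\\
There is a connection $\bp$ on $\T$, with field $\bar b+\beta$ as in Section \ref{sec:onebody} and $|\bar b-b|\le CM\eps^2$, such that $-\im\nabla+\cA_0$ is gauge equivalent to $\bp+A^\flat+A^\sharp$ on $\Lambda$ minus a finite set. Here
\begin{gather}
\eps^{-2}\|\beta\|_2^2+N|\bar b-b|\le C\Big(\cG+\eps\Big|\int\varrho\Big|+1\Big),\label{eq:beta}\\
\|A^\flat\|_1\le\frac{C\cG}{\eps M^{3/2}},\qquad\|A^\flat\|_2^2\le\frac{C\lambda\cG}M,\qquad\int|A^\sharp|\sqrt\rho\le C\eps^4\cB .\label{eq:A}
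\end{gather}
Moreover $\int\bar A\rho\le C\cB$, where $\bar A(x)$ is the supremum of the averages of $|A^\flat+A^\sharp|$ over disks of center $x$ and radius at most $1$.
\end{lemma}

\begin{proof}
Let $\sigma=\eps\,\Gamma*(\varrho-\tilde\varrho)$, so that $\|\sigma\|_1\le\cG/M$. Cover its support by a grid of squares $\square$ of side $\ell'=\eps^{-1}M^{-1/2}\ge\ell$. In each, choose a smooth probability density $\varphi_\square$ at scale $\ell'$. The rotated Bogovskii kernel
\[
K_\square(x,y)=2\pi(x-y)^\perp\int_1^\infty\varphi_\square(y+t(x-y))\,t\,dt,\qquad y\in\square,
\]
is supported in $x\in\square$, is bounded by $C/|x-y|$, and has $\curl_xK_\square=2\pi(\delta_y-\varphi_\square)$.

Treat each square and each sign separately. Let $n=\int_\square\sigma_\pm$, and draw $\lfloor n\rfloor$ independent points $y_i$ with law $\sigma_\pm\one_\square/n$. Let $A^\flat+A^\sharp$ be the sum of the fields
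\[
\pm\Big(\int_\square K_\square(x,y)\sigma_\pm(y)\,dy-\sum_iK_\square(x,y_i)\Big),
\]
where $A^\sharp$ collects the parts of the kernels with $|x-y|\le\eps^4$. On $\Lambda$, the curl of $\cA_0-A^\flat-A^\sharp$ is then
\[
b+2\pi\eps\,\Gamma*\tilde\varrho+2\pi\sum_{\square,\pm}\pm(n-\lfloor n\rfloor)\varphi_\square
\]
plus point fluxes $\pm2\pi$, which can be gauged away. We take this expression as the field on $\T$. To quantize its total flux, we spread a flux less than $2\pi$ smoothly over a strip outside $\Lambda$. Since $\varphi_\square\le CM\eps^2$ and $\sum n\le\cG/M$, we obtain \eqref{eq:adm} for $\beta$, as well as \eqref{eq:beta} and the bound on $\|A^\flat\|_1$.

The other bounds hold on average over the points. By independence, each square and sign contributes at most $C\lambda(\lfloor n\rfloor+(n-\lfloor n\rfloor)^2)\le C\lambda n$ to the mean of $\|A^\flat\|_2^2$. The mean of $\int|A^\sharp|\sqrt\rho$ is at most $C\eps^4\|\sigma\|_2\sqrt N$. Averages of $|\cdot-y|^{-1}$ over disks centered at $x$ are at most $C/|x-y|$, so the mean of $\int\bar A\rho$ is at most $C\ell'\eps\|\varrho\|_2\|\Gamma*\rho\|_2$. By \eqref{eq:crude} and Markov's inequality, one choice of points satisfies all three bounds.
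\end{proof}

\subsection{Second-order expansion}

We apply the gauge transformation to $\Psi$, and regard it as a vector in the Fock space over $\T$. Let $\mu$ and $V$ be as in Section \ref{sec:onebody}, and $H=\bp^2-\mu-V$.

\begin{prop}[\textbf{Reduction to the one-body problem}]\label{prop:second}\mbox{}\\
For every $0<\tau<1/2$ and all sufficiently small $\eps$,
\[
\cE\ge\int(\mu+V)\rho-\Tr H_-+(\esm-2\pi)N-C\tau(\cG+\eps^2\cB)-C\cN .
\]
\end{prop}

The proof takes four lemmas. Let $\xi_i$ be the eigenvalues of $H$, and $d_i$ the corresponding annihilators of particles ($\xi_i\ge0$) or holes ($\xi_i<0$). Errors are measured by
\begin{gather*}
\cK=\sum_i\min\Big(|\xi_i|,\frac{\lambda^2}2\Big)\|d_i\Psi\|^2,\qquad\cP=\sum_Q\langle n_Q^2\one(n_Q\ge M)\rangle,\\
\cX=\eps^2\cB+\cK+\cP+\cG\ge\eps^2N .
\end{gather*}
Let $K=K^\ell\one(|x|>\eps^4)$. It equals $\sm K_0$, where $0\le\sm\le1$ is radial with total variation at most $2$ in the radius. So
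\[
\operatorname{div}K=0,\quad\int K=0,\quad\|K\|_1\le C\ell,\quad\|K\|_2^2\le C\lambda,\quad|\widehat K(k)|\le C/|k| .
\]
Let $g(\xi)$ equal $1$ for $\xi\le\lambda^2$, $\lambda^2/\xi$ for $\lambda^2<\xi\le\eps^{-12}$, and $0$ beyond. Define
\begin{gather*}
\sy=\bp g(H)\psi,\qquad a(x)=\int K(x-y)\psi^*(y)\psi(y)\,dy,\qquad\Phi(x)=\psi(x)\Psi,\\
j(x)=\langle\sy(x)\Psi,\Phi(x)\rangle,\qquad\cI=2\re\int\langle\sy(x)\Psi,a(x)\Phi(x)\rangle\,dx .
\end{gather*}
Summing Lemma \ref{lem:local}(i) over dyadic energies gives $\|\sy(x)\|^2\le C\lambda^5$. Let $a^\sharp$ be defined like $a$, with the kernel $K^\ell-K$. Then $\cE=\int\|\widetilde D\Phi\|^2$, with $\widetilde D=\bp+A^\flat+A^\sharp+\eps a+\eps a^\sharp$. Put
\[
\cR=\int\|\widetilde D\Phi(x)-\sy(x)\Psi\|^2dx .
\]

\begin{lemma}[\textbf{Linearization}]\label{lem:linear}\mbox{}\\
We have $\cR\ge c\cP-C\cN-\eps^3N$ and
\[
\cE-\int(\mu+V)\rho+\Tr H_-\ge\cK+\eps\cI+\cR-2\int|A^\flat||j|-\eps^3\cB .
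\]
\end{lemma}

\begin{proof}
For increasing $f\ge0$ and $\phi\in L^2$, splitting $\phi$ into its parts inside and outside $Q$ gives
\begin{equation}\label{eq:mono}
\|f(n_Q)\psi(\phi)\Psi\|\le2\|\phi\|_2\|f(n_Q)\Psi\| .
\end{equation}
Take $f(n)=\min(1,2^{n-M})$, and insert $f(n_Q)^{1/2}$ in the integrand of $\cR$ for $x\in Q$. By \eqref{eq:excl}, \eqref{eq:mono} and $f(n-1)\ge f(n)/2$,
\[
\cR\ge\sum_Q\big\langle f(n_Q)\big(c\,n_Q(n_Q-1)-C\lambda^5\big)\big\rangle-C\cN .
\]
The inner bracket is at least $cn_Q^2/2$ if $n_Q\ge M/2$, and otherwise $f\le2^{-M/2}$. This proves the first claim.

Next, write $\cE=\cR+\int(2\re\langle\sy\Psi,\widetilde D\Phi\rangle-\|\sy\Psi\|^2)$. The terms with $a$ and $A^\flat$ appear in the statement. The term with $A^\sharp$ is $\prec\eps^4\cB$ by \eqref{eq:A}. So is the term with $a^\sharp$, because \eqref{eq:crude} and the Cauchy--Schwarz inequality give
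\begin{equation}\label{eq:UV}
\iint_{|x-y|\le\eps^4}\frac{(1+\rho(y))^{1/2}\rho_2(x,y)^{1/2}}{|x-y|}\le C\eps^4\cB .
\end{equation}
After an integration by parts, the remaining terms minus $\int(\mu+V)\rho$ give the expectation of the one-body operator
\[
(2g-g^2)H-(1-g)(\mu+V)(1-g)\ge\min(H,\lambda^2/2)-\lambda^2\one(H>\eps^{-12}),
\]
where $g=g(H)$. The expectation of the first term on the right is $\cK-\Tr H_-$. So it remains to show that $\|\one(H>\eps^{-12})\Phi\|^2\le C\eps^4\cB$.

Let $t=\eps^4$. Let $J\Phi(x)$ be the average, with weight $\varphi_t(z)$, of the parallel transport of $\Phi(x-z)$ to $x$ along the segment, for the connection $\bp$. Since $\|\bp J\|\le C/t$, we have $\|\one(H>\eps^{-12})J\Phi\|^2\le C\eps^4N$. Parallel transport for $\widetilde D$ differs from that for $\bp$ by a phase $\vartheta$, the line integral of $\widetilde D-\bp$. Using $|e^{\im\vartheta}-1|^2\le2|\vartheta|$ and averaging over $z$, we find
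\[
\|(1-J)\Phi\|^2\le Ct^2\cE+Ct\int\bar A\rho+Ct\eps\iint_{|x-y|\le4\ell}\frac{\rho_2}{|x-y|}\le Ct\cB
\]
by Lemma \ref{lem:vortex} and \eqref{eq:crude}.
\end{proof}

We have $\sy=\tilde u+\tilde v^*$ with $\tilde u=\bp g(H)u$. Below, $d$ and $d'$ denote particle fields $u,\tilde u$ or hole fields $v,\tilde v$, and
\[
\fb(z)=\int K(z-x)\,d(x)d'(x)\,dx,\qquad\fn(z)=\int K(z-x)\,d^*(x)d'(x)\,dx .
\]
In $\fb$, one field is a particle and the other a hole. In $\fn$, both are of the same kind.

\begin{lemma}[\textbf{Few excitations}]\label{lem:few}\mbox{}\\
There is a function $m=(M^2\eps^2+k)^{1/2}$, with $k\ge0$ and $\int k\le C\cK$, such that
\begin{equation}\label{eq:pair}
\|d(x)\Psi\|^2\le C(m+m^2)(x),\qquad\|d(x)d'(y)\Psi\|\le C\lambda^3(m(x)+m(y)),
\end{equation}
the second bound holding unless $d=d'=u$. Moreover,
\begin{equation}\label{eq:few}
\int\|d\Psi\|^2+\int\|\fb\Psi\|^2+\int\|\fn\Psi\|^2+\iint_{|x-y|\le6\ell}\|d(x)d'(y)\Psi\|^2\prec\ell^2\cX .
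\end{equation}
The bounds \eqref{eq:pair}, and those on the first two terms of \eqref{eq:few}, remain true if $\psi$ is replaced in each field by $\phi(H)\psi$, with $\phi$ in a finite family of functions bounded by $2$.
\end{lemma}

\begin{proof}
Split the spectrum of $|H|$ into $[0,M\eps]$, dyadic shells up to $1$, and the rest. Accordingly write $d=\sum_\xi d_\xi+d_>$, with $M\eps\le\xi\le1$. Let $k(x)$ be the sum, over the fields in use, of
\[
\sum_{\xi>M\eps}\xi\|d_\xi(x)\Psi\|^2+\|d_>(x)\Psi\|^2 .
\]
Then $\int k\le C\cK$. By Lemma \ref{lem:local}(i), $\|d_\xi(x)\|\le C\xi^{1/2}$, and therefore $\|d_\xi(x)\Psi\|\le C\min(\xi^{1/2},m\xi^{-1/2})$. Also $\|d_>(x)\|\le C\lambda^{5/2}$ unless $d=u$. Summing over $\xi$ gives the first bound in \eqref{eq:pair}. For the second, use that annihilators anticommute. Let the factor of higher energy, or the unbounded one, act on $\Psi$, and bound the other in norm.

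We have
\begin{equation}\label{eq:m}
\int m^2\le CM^2\cX,\qquad\int(m+m^2)\prec\cX/\eps\le\ell^2\cX .
\end{equation}
Together with $\|\fb\Psi\|\prec|K|*m$, this bounds the first two terms of \eqref{eq:few}. It also bounds the last one, except for the contribution of $u_>(x)u_>(y)$. For that, note that $u_>-\psi$ is a bounded annihilator. Distinguishing $n_{Q'}<M$ from $n_{Q'}\ge M$ and using \eqref{eq:mono}, we get
\begin{align*}
\int_Q\int_{Q'}\|u_>(y)u_>(x)\Psi\|^2dy\,dx&\le C\int_Q\|(1+n_{Q'})^{1/2}u_>(x)\Psi\|^2dx\\
&\le CM\int_Qk+C\big\langle(1+n_Q)n_{Q'}\one(n_{Q'}\ge M)\big\rangle .
\end{align*}
The sum over pairs of squares at distance at most $6\ell$ is at most $C\ell^2(M\cK+\cP)$. Finally, normal ordering $\fn^*\fn$ and using $|K|*|K|\le C\lambda$ gives
\[
\int\|\fn\Psi\|^2\prec\int\|d'\Psi\|^2+\iint_{|x-y|\le6\ell}\|d(x)d'(y)\Psi\|^2 .\qedhere
\]
\end{proof}

By Lemma \ref{lem:local}(ii), $|P(x,x)-1|+|(\bp P)(x,x)|\le CM\lambda\eps$. Normal ordering $\sy^*\psi$, and using \eqref{eq:pair} and $\|\tilde u(x)\|\le C\lambda^{5/2}$, gives $|j|\le C\lambda^3m$. Hence, by \eqref{eq:A},
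\begin{equation}\label{eq:vortexcost}
\int|A^\flat||j|\le C\lambda^3\big(M\eps\|A^\flat\|_1+\|A^\flat\|_2\cK^{1/2}\big)\le C\lambda^4M^{-1/2}\cX=o(1)\cX .
\end{equation}

\begin{lemma}[\textbf{Paramagnetic term}]\label{lem:para}\mbox{}\\
We have $\eps\cI\ge-\eps bN-2\eps(\kappa N\cK)^{1/2}-o(1)\cX$.
\end{lemma}

\begin{proof}
We normal order $\sy^*(x)\psi^*(y)\psi(y)\psi(x)$ with respect to $\Omega$. Since $\eps\ell=\eps^{1/8}$, contributions to $\cI$ that are $\prec\ell\cX$ are negligible.

\emph{Step 1: terms with contractions.} By \eqref{eq:pair}, the expectation of a normal ordered product of two fields at $x$ and $y$ is $\prec(m+m^2)(x)+(m+m^2)(y)$. The direct contractions are $(\bp P)(x,x)$ and $P(y,y)$. We may subtract $1$ from the latter, because $\int K=0$. Both are then $\prec\eps$, and all direct terms are negligible by \eqref{eq:m}.

In the transversal gauge centered at $y$,
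\[
K(x-y)\cdot\bp_x=-\im K(x-y)\cdot\nabla_x+\sm(x-y)\big(\bar b/2+\tilde\beta\big).
\]
The first operator on the right is symmetric and kills $P^y$. Lemma \ref{lem:local}(ii) thus gives, for $|x-y|\le3\ell$,
\[
|K(x-y)\cdot\bp_xP(x,y)|\prec\eps|P(x,y)|+\eps|K(x-y)|+\eps^2 .
\]
The integral of the right side over this range, in either variable, is $\prec\eps\ell$. In the terms with one exchange contraction we may let $K\cdot\bp_x$ act on $P$, integrating by parts if necessary. These terms are therefore negligible. In the term with two exchange contractions, the first operator only sees $r=P(\cdot,y)-P^y$ on both sides, and contributes $\prec\ell\eps^2N$. What remains is
\[
-\iint\sm(x-y)(\bar b+2\tilde\beta)|P(x,y)|^2=-(1+o(1))\,bN .
\]
Here we used $\int|P(x,y)|^2dx=1+o(1)$, the local convergence of $P$, and $\sm\to1$.

\emph{Step 2: quartic terms with both creators and annihilators.} A term with three annihilators has the form $\int\fn(z)d(z)d'(z)\,dz$, where $d,d'$ are a particle and a hole. Its expectation is $\prec\ell\cX^{1/2}\|m\|_2$ by Lemma \ref{lem:few}. The same holds for terms with three creators. A term with two annihilators is bounded by $\iint|K|\,\|dd'\Psi\|\,\|d''d'''\Psi\|$. One of the two pairs contains $\tilde u$ or $\tilde v$, and so satisfies \eqref{eq:pair}. The other either satisfies \eqref{eq:pair} or is $u(x)u(y)$. By the Cauchy--Schwarz inequality and \eqref{eq:few}, the term is $\prec\|K\|_2\|m\|_2\,\ell\cX^{1/2}$. All these terms are negligible.

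\emph{Step 3: energy cut-offs.} After an integration by parts, the remaining terms equal $2\re\langle W'\rangle$, with
\[
W'=\iint K(x-y)\cdot\tilde v(x)v(y)u(y)\big((1+g(H))u\big)(x)\,dx\,dy .
\]
Let $\xi_0=\lambda^{-30}$. Choose a smooth $0\le\zeta\le1$, equal to $1$ for $2\xi_0\le|\xi|\le\lambda^2/4$ and supported in $\xi_0\le|\xi|\le\lambda^2/2$, with derivatives $\prec1$. Put $W=W[K,\zeta]$. Then $W'-W$ is a finite sum of terms in which some field is restricted to $\xi\ge\lambda^2/4$ or to $|\xi|\le2\xi_0$. The anticommutation relations and Lemma \ref{lem:local}(i) give
\[
\|\fb^*\Psi\|^2\le\|\fb\Psi\|^2+\|\fb^*\Omega\|^2,\qquad\|\fb^*\Omega\|^2\le C\|K\|_2^2\le C\lambda .
\]
The last bound improves to $C\lambda\xi_0$ if $\fb$ contains a field with $|\xi|\le2\xi_0$.

A high-energy field $d$ is a particle field, with $\int\|d\Psi\|^2\le C\lambda^{-2}\cK$. We let it act on $\Psi$, bound the hole field at the same point in norm, and let the other pair act on the left as $\fb^*$. In the presence of a low-energy field, we let the pair containing it act as $\fb^*$, and use \eqref{eq:pair} for the other pair. Up to negligible terms, this gives
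\[
|\langle W'-W\rangle|\le C\big(\lambda^{-1/2}+(\lambda\xi_0)^{1/2}\lambda^3M\big)(N\cX)^{1/2}\le o(1)\cX/\eps .
\]

\emph{Step 4: the main term.} Write $S=S[K,\zeta]=\frac1{4!}\sum s_{ijkl}d_id_jd_kd_l$ with antisymmetric coefficients, and put $T_l=\frac1{3!}\sum s_{ijkl}d_id_jd_k$. Then $W=\sum_l|\xi_l|T_ld_l$, so
\[
|\langle W\rangle|^2\le\cK\sum_l|\xi_l|\,\|T_l^*\Psi\|^2,\qquad\sum_l|\xi_l|\,\|T_l^*\Omega\|^2=\langle S^*\Omega,W^*\Omega\rangle .
\]
Let $\partial^nS$ be the tensor of $n$-th derivatives of $S$ with respect to the variables $d_i$. Normal ordering $T_lT_l^*$ gives
\[
\sum_l|\xi_l|\,\|T_l^*\Psi\|^2\le\langle S^*\Omega,W^*\Omega\rangle+C\lambda^2\sum_{n=1}^3\|(\partial^nS)\Psi\|^2 .
\]
A derivative replaces a field at $x$ by its one-particle vector $\phi_x$. The maps $f\mapsto\int f(x)\phi_x\,dx$ and $f\mapsto\int f(x)\phi_x\otimes\phi'_x\,dx$ have norm $\prec1$ on $L^2$, by Lemma \ref{lem:local}(i). Each field $d$ in $W[K,\zeta e^{-t|\cdot|}]$ satisfies $\|d(x)\|\prec1$ and $\int\|d\Psi\|^2\prec e^{-t\xi_0}\cK$. For $n\le3$ at least one field survives, and we let it act on $\Psi$. The kernel $K$ then enters through $\|K\|_1$ if all derivatives fall at the same point, and through $\|K\|_2$ otherwise. Integrating over $t$ gives $\|(\partial^nS)\Psi\|^2\prec\ell^2\cK$.

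By Wick's theorem, $\langle S^*\Omega,W^*\Omega\rangle$ is an integral of two factors $K$ against four kernels of the type in Lemma \ref{lem:local}(iv), with an extra decay $e^{-ct\xi_0}$. The kernels form either one closed loop through all four points, or two loops through two points each. Every loop is gauge invariant and decays rapidly with its diameter. Since $\|K\|_2^2\le C\lambda$, replacing each loop by its free value changes the integral by $o(N)$. Lemma \ref{lem:free}(i) now gives $\langle S^*\Omega,W^*\Omega\rangle=(\kappa+o(1))N$. Thus $|\langle W\rangle|\le(\kappa N\cK)^{1/2}+o(1)\cX/\eps$.
\end{proof}

\begin{lemma}[\textbf{Diamagnetic term}]\label{lem:dia}\mbox{}\\
We have $\cR\ge\frac{3\pi}2\eps^2N-o(1)\cX$.
\end{lemma}

\begin{proof}
Fix $R$, on which constants may depend, and let $Z=Z_R$ be as in Section \ref{sec:ph}. The operators $Z(x)$ and $\bp\cdot Z(x)$ are uniformly bounded, and
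\[
\cR\ge2\eps\re\int\big\langle Z\Psi,\big(\bp(1-g(H))+A^\flat+A^\sharp+\eps a^\sharp+\eps a\big)\Phi\big\rangle-\eps^2\int\|Z\Psi\|^2 .
\]
After an integration by parts, the term with $\bp$ is at most $C\eps\lambda^{-1}(N\cK)^{1/2}$ in absolute value. The next three terms are $o(1)\cX$ by \eqref{eq:A} and \eqref{eq:UV}.

We claim that in $\int\langle Z^*\cdot a\psi\rangle$ and $\int\langle Z^*\cdot Z\rangle$ we may replace $\Psi$ by $\Omega$, with an error $\prec\ell(N\cX)^{1/2}+\ell^2\cX$. Multiplied by $\eps^2$, this error is $o(1)\cX$. Indeed, $a$ is the sum of $\fb$, $\fb^*$, two operators $\fn$, and a scalar $\prec\eps\ell$. Hence $\int\|a\Psi\|^2\prec N+\ell^2\cX$. Since $\|[a,Z]\|\prec1$, the term $\int\langle aZ\Psi,u\Psi\rangle$ obeys the claimed bound by \eqref{eq:few}. In $\langle Z^*\cdot av^*\rangle$, commute $\fb^*$ to the left and $\fb,\fn$ to the right, and use \eqref{eq:few}. The commutators are polynomials in fields of norm $\prec1$. The new annihilators that occur have the form $\int K(x-y)\phi(y)d(y)\,dy$ with $\|\phi\|_2+\|\phi\|_\infty\le C$. On $\Psi$, their squared norm is at most $C\int|K(x-y)|^2\|d(y)\Psi\|^2dy$. Normal ordering these polynomials and $Z^*\cdot Z$, and using \eqref{eq:few} again, proves the claim.

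The vacuum expectations are given by Wick's theorem. Apart from the scalar just mentioned, $K(x-y)$ is integrated in $y$ against products of two kernels bounded in $L^2\cap L^\infty$. The region $|x-y|>R'$ therefore contributes $O(1/R')$ per unit area. On bounded regions the kernels converge to the free ones. In the notation of Lemma \ref{lem:free}(ii), we obtain
\[
\cR\ge\eps^2N\big(2\re\langle Z_R(0)\Omega,\Xi\rangle-\|Z_R(0)\Omega\|^2\big)-o(1)\cX .
\]
The bracket tends to $3\pi/2$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
Insert \eqref{eq:vortexcost} and Lemma \ref{lem:para} in Lemma \ref{lem:linear}. Bound $(1-\tau)\cR$ by Lemma \ref{lem:dia}, and $\tau\cR$ by the first claim of Lemma \ref{lem:linear}. Finally use
\[
\cK-2\eps(\kappa N\cK)^{1/2}\ge\tau\cK-\frac{\kappa\eps^2N}{1-\tau}.
\]
For small $\eps$, the terms $\tau\cK+c\tau\cP$ absorb $o(1)(\cK+\cP)$.
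\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
We apply Proposition \ref{prop:second} twice, letting $\tau$ tend to zero slowly with $\eps$.

First take $\mu=4\pi$ and $V=4\pi\,\Gamma*\tilde\varrho$, which satisfies \eqref{eq:adm}. Then
\[
\int(\mu+V)\rho-\frac1{8\pi}\int_\T(\mu+V)^2=4\pi N-2\pi|\T|+4\pi\int\tilde\varrho\,(\Gamma*\rho-1)-2\pi\|\Gamma*\tilde\varrho\|_2^2 .
\]
The last norm satisfies $\|\Gamma*\tilde\varrho\|_2^2\le\cG$. By \eqref{eq:noise}, the expectation of $\int\tilde\varrho\,(\Gamma*\rho-1)$ is $\E\cG+O(M\eps^{9/4}N)$. Recall that $|\T|/N\to1$ at fixed $\eps$, and that $\E\cB\le CN$. With \eqref{eq:traceA} and Lemma \ref{lem:measure} we get
\begin{equation}\label{eq:first}
E_0\ge\esm N+\pi\,\E\cG-o(\eps^2)N .
\end{equation}

Next take $V=0$. Let $\bar\nu=2\pi/\bar b$, let $q$ be an integer nearest to $\bar\nu$, and put $\bar\theta=|\bar\nu-q|$. Choose $\mu=(2q\pm3/4)\bar b$, with the sign of $\bar\nu-q$. Then
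\[
\mu-\frac{\bar b}{2\pi}\sum_{n\ge0}\big(\mu-(2n+1)\bar b\big)_+=2\pi+\frac{\bar b^2}{2\pi}\bar\theta\Big(\frac34-\bar\theta\Big)\ge2\pi+cb^2\theta-C|\bar b-b|,
\]
because $|\bar\theta-\theta|\le C\eps^{-2}|\bar b-b|$. By \eqref{eq:noise}, $\E|\int\varrho|\le C\eps^{5/4}N+C\ell\sqrt N$. Hence \eqref{eq:traceB} and \eqref{eq:beta} give
\begin{equation}\label{eq:secondbound}
E_0\ge(\esm+cb^2\theta)N-C\,\E\cG-o(\eps^2)N .
\end{equation}
A fixed convex combination of \eqref{eq:first} and \eqref{eq:secondbound} eliminates $\E\cG$. It remains to minimize over $\Psi_0$ and let $N\to\infty$.
\end{proof}

\section{Oscillations and Meissner effect}

\begin{proof}[Proof of Theorem \ref{thm:osc}]
For $B=0$ we have $b=2\pi\eps$, $\nu=1/\eps$ and $\esm=2\pi-(\pi/2+\kappa)\eps^2$. If $\eps=1/(q+s)$ with $|s|\le1/2$, then $\theta=|s|$, and $\esm$ differs from its value at $s=0$ by $O(q^{-3})$. The two displayed formulas follow from \eqref{eq:main}. Taking $s=\pm1/2$ shows that $e$ is not monotone, and that $\eps^{-2}(e(1-\eps)-2\pi)$ has no limit. Finally, $2\pi\theta(1-\theta)\le\pi/2$ gives
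\[
2\pi-C\eps^2\le e(1\pm\eps)\le2\pi-(\kappa-o(1))\eps^2,
\]
which proves the remaining statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meissner}]
Let $\eps=1/q$ and $B=2\pi s/q^2$ with $|s|\le1/2$. Then $\nu=q-s+O(1/q)$, so $\theta=|s|+O(1/q)$ and $b^2\theta/2\pi=|B|+O(q^{-3})$. The value of $\esm$ differs from that at $B=0$ by $O(q^{-3})$. We conclude by applying \eqref{eq:main} at $B$ and at $0$.
\end{proof}

\end{document}
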